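\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\Pm}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\e}{\varepsilon}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\one}{\mathbf 1}

\title[A cavity method for mean-field limits]{A cavity method for mean-field limits:\\Coulomb and Newton forces on arbitrary time intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the three-dimensional Vlasov-Poisson equation, on every bounded time interval, from point particles with the exact Coulomb or Newton force and a vanishing noise in the positions. The diffusivity only has to satisfy $\nu\gg(\log N)^{3/2}/N$. Up to a logarithm, the displacement due to the noise is then as small as the one expected from the discreteness of the system itself. The initial density is merely bounded and compactly supported, and the force needs no sign, symmetry or potential. The proof hides the influence of one particle in the noise of the others, which turns it into a test particle. The same method covers every integrable force in any dimension, at an explicit noise level. We do not remove the noise: the deterministic problem remains open beyond the short times treated by He and Lin.
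\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
We study $N$ point particles in $\Omega=\R^d$ or $\T^d$, with phases $Z_i=(X_i,V_i)\in\D:=\Omega\times\R^d$, evolving according to
\begin{equation}\label{eq:SDE}
dX_i=V_i\,dt+\sqrt{2\nu}\,dB_i,\qquad
dV_i=\frac1{N-1}\sum_{j:j\ne i}K(X_i-X_j)\,dt,\qquad1\le i\le N.
\end{equation}
The $B_i$ are independent Brownian motions, independent of the initial data, and $\nu=0$ gives Newton's equations. As $N\uparrow\infty$ and $\nu\downarrow0$, the $k$-particle marginals $F_{N,k}$ should converge to $f^{\otimes k}$, where $f$ solves the Vlasov equation
\begin{equation}\label{eq:Vlasov}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E:=K\ast\rho_f,\qquad\rho_f:=\int_{\R^d}f\,dv,\qquad f|_{t=0}=f_\circ.
\end{equation}
The main case of interest is $K(x)=\pm x/|x|^3$ in $\R^3$, for which \eqref{eq:Vlasov} is the Vlasov-Poisson equation. This force lies outside the square-integrable class treated by Bresch, Duerinckx and Jabin~\cite{BDJ}. He and Lin~\cite{HL1,HL2} have recently reached it at $\nu=0$, for smooth data and on a short time interval. We are concerned here with arbitrary times.

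The initial law $F_N^\circ$ is a symmetric probability density on $\D^N$. We assume that, for some constants $R_\circ,\Lambda$ independent of $N$,
\begin{equation}\label{eq:init}
\operatorname{supp}F_N^\circ\subset\{|z|\le R_\circ\}^N,\qquad
F_N^\circ(z_1,\dots,z_N)\le\Lambda\int_\D F_N^\circ(z,z_2,\dots,z_N)\,dz.
\end{equation}
The second condition bounds the conditional density of one particle given the others. The initial distance to $f_\circ$ is measured by
\[\eta_N:=\E\,W_1\Big(\frac1N\sum_{i=1}^N\delta_{Z_i(0)},f_\circ\Big).\]
If $F_N^\circ=f_\circ^{\otimes N}$ with $f_\circ$ bounded and compactly supported, then \eqref{eq:init} holds and $\eta_N\to0$.

\subsection{Main results}
Denote by $\bar Z_i=(\bar X_i,\bar V_i)$ the characteristic of \eqref{eq:Vlasov} issued from $Z_i(0)$. Weak solutions are always taken narrowly continuous in time, with values in probability densities.

\begin{theorem}[Coulomb-type forces]\label{th:main}
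Let $\Omega=\R^3$, and let $K\in C^1(\R^3\setminus\{0\};\R^3)$ satisfy
\begin{equation}\label{eq:K}
|K(x)|+|x||\nabla K(x)|\le C_K|x|^{-2}.
\end{equation}
Let $T>0$, let $f$ be a bounded, compactly supported weak solution of \eqref{eq:Vlasov} on $[0,T]$, and assume \eqref{eq:init}. Then, for all $N\ge3$ and $0<\nu\le1$, the system \eqref{eq:SDE} has a unique global collision-free solution, and
\begin{equation}\label{eq:main}
\E\Big[1\wedge\sup_{t\le T}|Z_1(t)-\bar Z_1(t)|\Big]\le C\Big(\frac{(\log N)^{3/2}}{N\nu}+\nu+\eta_N\Big)^{1/C},
\end{equation}
where $C$ depends only on $T,f,C_K,R_\circ,\Lambda$. In particular, if $\eta_N\to0$ and
\begin{equation}\label{eq:nu}
\frac{(\log N)^{3/2}}N\ll\nu\ll1,
\end{equation}
then $F_{N,k}(t)\rightharpoonup f(t)^{\otimes k}$ narrowly, for every $k\ge1$ and $t\in[0,T]$.
\end{theorem}

For $K=\pm x/|x|^3$, every bounded and compactly supported datum generates a global weak solution with a bounded field on bounded time intervals~\cite{LP91}. This solution is bounded and compactly supported on such intervals, and it is unique in this class~\cite{Loeper}. The following statement is therefore unconditional.

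\begin{corollary}[Vlasov-Poisson for all times]
Let $K=\pm x/|x|^3$, let $f_\circ$ be any bounded, compactly supported probability density on $\R^6$, and let $F_N^\circ=f_\circ^{\otimes N}$. Under \eqref{eq:nu}, we have $F_{N,k}(t)\rightharpoonup f(t)^{\otimes k}$ for all $k\ge1$ and all $t\ge0$.
\end{corollary}

\begin{remark}\
\begin{enumerate}[(a)]
\item \emph{What is not proved.}\\
The ultimate goal is the same corollary with $\nu=0$. We fall short of it, and the noise is used in an essential way.

\item \emph{Size of the noise.}\\
The following heuristic count explains the scale in \eqref{eq:nu}. A passage with impact parameter $b$ deflects a particle by about $1/(Nb)$, and each particle has about $Nb^2$ such passages per unit time. Each dyadic scale thus contributes $1/N$ to the mean square deflection, for a total of order $(\log N)/N$. This is the classical collision rate. Condition \eqref{eq:nu} exceeds it only by a factor $\sqrt{\log N}$. We do not expect our method to work below the collision rate.

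\item \emph{Where the noise acts.}\\
The points $X_i-\sqrt{2\nu}B_i$ obey Newton's equations, with forces computed from slightly displaced positions. For $\nu=(\log N)^2/N$, this displacement has size $N^{-1/2}\log N$. The model differs from the more common one with velocity diffusion, and neither model contains the other.

\item \emph{Regularity and initial chaos.}\\
No derivative of $f$ is used, so water-bag data are allowed. We also do not assume that $F_N^\circ$ is close to $f_\circ^{\otimes N}$ in relative entropy or in $\chi^2$-divergence.
\end{enumerate}
\end{remark}

\subsection{Extension to integrable forces}
For a general kernel $K\in L^1(\T^d;\R^d)$, set
\[s_N:=\inf\big\{N^{-1/2}\|K'\|_{L^2}+\|K''\|_{L^1}\,:\,K=K'+K''\big\}.\]
This quantity tends to zero. Up to a constant, it bounds the $L^1$ sampling error of the force field of $N$ independent particles. We show that any vanishing noise of larger amplitude suffices. To avoid questions of existence for such rough kernels, we use mollifications $K_\e=K\ast\varphi_\e$, with $\varphi_\e$ a smooth nonnegative approximate identity. No lower bound on $\e$ is imposed.

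\begin{theorem}[Integrable forces]\label{th:L1}
Let $\Omega=\T^d$ with $d\ge1$, and let $K\in L^1(\T^d;\R^d)$. Let $f\in C^1([0,T]\times\D)$ be a compactly supported solution of \eqref{eq:Vlasov}. Consider \eqref{eq:SDE} with kernel $K_\e$ and $F_N^\circ=f_\circ^{\otimes N}$. Then, for all $t\le T$ and $0<\nu\le1$,
\begin{multline*}
\big\|\Law(Z_1,X_2,\dots,X_N)(t)-f(t)\otimes\Law(X_2,\dots,X_N)(t)\big\|_{TV}\\
\le C\Big(\big(s_N^2/\nu\big)^{1/4}+\sqrt\nu+\|K-K_\e\|_{L^1}\Big),
\end{multline*}
where $C$ is independent of $N,\nu,\e$. If $s_N^2\ll\nu\ll1$ and $\e\to0$, at any speed, then $F_{N,k}(t)\rightharpoonup f(t)^{\otimes k}$ for every $k\ge1$.
\end{theorem}

For instance, if $|K(x)|\lesssim|x|^{-\gamma}$ with $\frac d2<\gamma<d$, splitting at $|x|=N^{-1/d}$ gives $s_N\lesssim N^{\gamma/d-1}$. The whole integrable Riesz range is thus covered, with either sign. For the 3D Coulomb singularity, this criterion requires $\nu\gg N^{-2/3}$. Theorem~\ref{th:main} improves on it by using the short duration of encounters.

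\subsection{The cavity method}
A test particle, which feels the others but does not act on them, is easy to handle. Whatever the other trajectories are, its flow preserves volume. Its conditional density therefore stays bounded, and this is all that a stability estimate for \eqref{eq:Vlasov} requires. The difficulty for true particles is feedback: a small recoil may be amplified by close encounters elsewhere and then come back.

We do not estimate this amplification. Particle $1$ changes the velocity of particle $k$ by
\[w_k(t)=\frac1{N-1}\int_0^tK(X_k-X_1)\,ds.\]
Since forces depend only on positions, $w_k$ enters the dynamics only as a drift in the equation for $X_k$. Girsanov's theorem removes this drift exactly. The resulting law is close to the true one as soon as $\sum_k|w_k|^2\ll\nu$, and this condition needs to be checked only for a test particle.

To check it at the level \eqref{eq:nu}, we show that a test particle rarely stays close to another particle. We have no information on the other trajectories, which may cluster or turn abruptly. The estimate is therefore proved for \emph{arbitrary} continuous trajectories. It comes from comparing two test trajectories that are close at two different times; see Lemma~\ref{lem:two}.

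Several ingredients have precedents. Removing finitely many particles by a partial Girsanov transform goes back to Jabir, Talay and Toma\v sevi\'c~\cite{JTT}, for first-order systems with fixed noise; see also~\cite{Tom}. Integrating a pointwise Lipschitz bound along a volume-preserving flow is the idea of Crippa and De Lellis~\cite{CDL}, used for particle systems in~\cite{BHJ}. Time averaging of encounters is exploited in~\cite{HJ,DJ2}. The final stability argument is of the type of~\cite{Dob,Loeper}.

\subsection{Comparison with previous results}
\subsubsection{Deterministic dynamics}
Hauray and Jabin~\cite{HJ} treat forces $|x|^{-\gamma}$ with $\gamma<1$. The duality method of~\cite{BDJ} covers all of $L^2_{\rm loc}$. Duerinckx and Jabin reach the 2D Coulomb force in~\cite{DJ1}, and the range $\gamma<9-\sqrt{51}$ in 3D, for short times, in~\cite{DJ2}.

He and Lin~\cite{HL1,HL2} treat the exact 3D Coulomb and Newton forces, for independent data with $f_\circ\in C_c^\infty$, up to an explicit time $T_0(f_\circ)<0.089$. Scaling extends the repulsive result to longer times for sufficiently dilute data. Theorem~\ref{th:main} does not contain their results, since it needs noise. In exchange, it applies to all times, to discontinuous densities and to non-potential forces.

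\subsubsection{Dynamics with noise}
With fixed velocity diffusion, repulsive Coulomb forces are treated in~\cite{BJS,FW,JW}. A short-time result including attraction is announced in~\cite{DJ2}. The limit is then a Vlasov-Fokker-Planck equation. Nam and Nguyen~\cite{NN} allow a velocity diffusion $N^{-\delta}$ with $\frac12<\delta<1$, and so obtain the Vlasov equation, but for sub-Coulomb forces only.

\subsubsection{Forces with cutoff}
On arbitrary time intervals, Vlasov-Poisson is derived with a cutoff radius $N^{-1/3+}$ in~\cite{LP17} and $N^{-5/12+}$ in~\cite{FP}. In Theorem~\ref{th:main} the force is not modified, and even the noise amplitude can be taken polynomially smaller than these radii.

\subsection{Organization of the paper}
Section~\ref{sec:cavity} compares the true system with the cavity system, in which particle $1$ is a test particle. Section~\ref{sec:cost} estimates the error in this comparison for Coulomb-type forces. Theorems~\ref{th:main} and~\ref{th:L1} are proved in Sections~\ref{sec:stab} and~\ref{sec:ext}. Well-posedness of the singular system is shown in Appendix~\ref{sec:app}.

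\section{Cavity reformulation}\label{sec:cavity}
In this section, the kernel in \eqref{eq:SDE} is a bounded Lipschitz function $K_\e$. No constant will depend on its supremum or on its Lipschitz norm. Write $n:=N-1$, and lift positions to $\R^d$ if $\Omega=\T^d$.

We work on the canonical space of initial velocities and continuous position paths on $[0,T]$. Let $\Fc_t$ be generated by the initial velocities and by the positions up to time $t$. On this space, define the adapted processes
\begin{equation}\label{eq:Vw}
V_i(t):=V_i(0)+\frac1n\sum_{j:j\ne i}\int_0^tK_\e(X_i-X_j)\,ds,\qquad
w_k(t):=\frac1n\int_0^tK_\e(X_k-X_1)\,ds,
\end{equation}
where $1\le i\le N$ and $2\le k\le N$. Let $\Pm$ be the law of the true system, under which each $X_i$ has drift $V_i$. Let $\Q$ be the law of the \emph{cavity system}, with the same initial law,
\begin{equation}\label{eq:cavity}
dX_1=V_1\,dt+\sqrt{2\nu}\,dB_1,\qquad dX_k=(V_k-w_k)\,dt+\sqrt{2\nu}\,dB_k,\quad k\ge2.
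\end{equation}
Under $\Q$, the pairs $(X_k,V_k-w_k)_{k\ge2}$ solve the system from which particle $1$ has been removed. Particle $1$ moves in their field
\[E_N(t,x):=\frac1n\sum_{k\ge2}K_\e(x-X_k(t)).\]

\begin{lemma}[Hiding one particle]\label{lem:hide}
Let $\sigma\le T$ be a stopping time, and set
\[\theta_k:=\frac1n\int_0^\sigma|K_\e(X_k-X_1)|\,dt,\qquad a:=\E_\Q\Big[1\wedge\frac T\nu\sum_{k\ge2}\theta_k^2\Big].\]
Then
\begin{equation}\label{eq:kappa}
\kappa:=\sup_{A\in\Fc_\sigma}|\Pm(A)-\Q(A)|\le2\sqrt a.
\end{equation}
\end{lemma}

\begin{proof}
The $w_k$ are bounded. By Girsanov's theorem, the density of $\Pm$ with respect to $\Q$ is the stochastic exponential of the $\Q$-martingale
\[M_t:=\frac1{\sqrt{2\nu}}\sum_{k\ge2}\int_0^tw_k\cdot dB_k.\]
Its bracket satisfies $\langle M\rangle_\sigma\le\frac T{2\nu}\sum_k\theta_k^2$. Let $\sigma'$ be the first time at which $\langle M\rangle=1$. On $\Fc_{\sigma\wedge\sigma'}$, the relative entropy of $\Q$ with respect to $\Pm$ equals $\frac12\E_\Q\langle M\rangle_{\sigma\wedge\sigma'}\le a/2$. By Pinsker's inequality, the two laws differ by at most $\sqrt a/2$ on this $\sigma$-algebra.

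If $A\in\Fc_\sigma$, then $A':=A\cap\{\langle M\rangle_\sigma<1\}$ belongs to $\Fc_{\sigma\wedge\sigma'}$. Hence
\[\Pm(A)\ge\Pm(A')\ge\Q(A')-\tfrac12\sqrt a\ge\Q(A)-a-\tfrac12\sqrt a.\]
Applying this also to $A^c$, and using $a\le1$, gives \eqref{eq:kappa}.
\end{proof}

Under $\Q$, let $\Gc$ be the $\sigma$-algebra generated by $Z_2(0),\dots,Z_N(0)$ and by all the Brownian motions in \eqref{eq:cavity}. Set $b:=\sqrt{2\nu}B_1$.

\begin{lemma}[Test particle]\label{lem:test}
Under $\Q$, the paths $(X_k,V_k-w_k)_{k\ge2}$ are $\Gc$-measurable. Moreover,
\[Z_1(t)=\Phi_t(Z_1(0))+(b_t,0),\]
where $\Phi_t$ is a $\Gc$-measurable volume-preserving homeomorphism of $\D$. Consequently, given $\Gc$, the law of $Z_1(t)$ has a density bounded by $\Lambda$.
\end{lemma}

\begin{proof}
The first claim holds because particles $2,\dots,N$ solve a closed system with Lipschitz coefficients. The pair $(Y,V):=(X_1-b,V_1)$ solves
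\begin{equation}\label{eq:flow}
\dot Y=V,\qquad\dot V=E_N(t,Y+b_t).
\end{equation}
Given $\Gc$, this is an ODE with a Lipschitz, divergence-free vector field, and we let $\Phi_t$ be its flow. By \eqref{eq:init}, the conditional density of $Z_1(0)$ given $\Gc$ is at most $\Lambda$.
\end{proof}

We will always stop so that $|X_1|,|V_1|\le R$ on $[0,\sigma]$, for some fixed $R$. (On the torus, only the bound on $V_1$ is needed.) Lemma~\ref{lem:test} then gives, for every $\Gc$-measurable function $g\ge0$ of position,
\begin{equation}\label{eq:one}
\E_\Q\big[\one_{t\le\sigma}\,g(X_1(t))\,\big|\,\Gc\big]\le C\Lambda R^d\int_{B_R}g(x)\,dx,
\end{equation}
where $B_R$ is the ball of radius $R$, or the whole torus.

\section{The cost of hiding a Coulomb particle}\label{sec:cost}
In this section and the next, we work under the assumptions of Theorem~\ref{th:main}. We use the kernel $K_\e(x):=\chi(|x|/\e)K(x)$, where $\chi$ is smooth, takes values in $[0,1]$, vanishes on $[0,\frac12]$ and equals $1$ on $[1,\infty)$. It satisfies \eqref{eq:K} uniformly in $\e$, and $\|K-K_\e\|_{L^1}\le C\e$. All constants are independent of $N,\nu,\e$. We set $L:=\log N$ and assume
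\begin{equation}\label{eq:wlog}
N\nu\ge L^{3/2},
\end{equation}
since \eqref{eq:main} is trivial otherwise.

Let $\omega(r):=r(1-\log r)$ for $r\le1$, and $\omega(r):=1$ for $r\ge1$. This function is concave and nondecreasing.

\begin{lemma}\label{lem:kernel}
For all $y,y'\ne0$ and $\ell>0$,
\begin{equation}\label{eq:secant}
|K(y)-K(y')|\le C\sum_{u\in\{y,y'\}}\Big(\frac{|y-y'|}{(|u|+\ell)^3}+\frac{\one_{|u|\le\ell}}{|u|^2}\Big),
\end{equation}
and the same holds for $K_\e$. Moreover, for every $R\ge1$ and all $y,y'$,
\begin{equation}\label{eq:loglip}
\int_{B_R}|K(x-y)-K(x-y')|\,dx\le C_R\,\omega(|y-y'|).
\end{equation}
\end{lemma}

\begin{proof}
Assume $|y|\le|y'|$. We always have $|K(y)|+|K(y')|\le C|y|^{-2}$, which settles the case $|y|\le\ell$. It also gives the bound $C|y-y'||y|^{-3}$ when $|y-y'|\ge|y|/2$. When $|y-y'|\le|y|/2$, the same bound follows from the gradient estimate. This proves \eqref{eq:secant}.

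For $|y-y'|\le1$, estimate \eqref{eq:loglip} follows by integrating \eqref{eq:secant} with $\ell=|y-y'|$. Otherwise it follows from $\sup_y\int_{B_R}|x-y|^{-2}dx\le CR$.
\end{proof}

Since $\rho_f$ is bounded and compactly supported, the field $E$ is bounded. By \eqref{eq:loglip}, applied to $K(-\cdot)$, it also satisfies
\begin{equation}\label{eq:E}
|E(t,x)-E(t,x')|\le C\omega(|x-x'|).
\end{equation}
By the classical theory of log-Lipschitz fields, the characteristic flow $\Psi_t$ is well defined, it is H\"older continuous uniformly in $t\le T$, and $f(t)=(\Psi_t)_\#f_\circ$. Fix $R$ such that $|\bar Z_i(t)|\le R-1$ for all $t\le T$, and define
\begin{equation}\label{eq:sigma}
\sigma:=T\wedge\inf\{t:|Z_1(t)-\bar Z_1(t)|\ge1\}.
\end{equation}
Then $|Z_1|\le R$ on $[0,\sigma]$, so that \eqref{eq:one} applies.

We next control how fast the field $E_N$ separates nearby test trajectories. Define
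\[h(t,x):=\frac1n\sum_{k\ge2}\frac1{(|x-X_k(t)|+\frac1N)^3},\qquad
e(t,x):=\frac1n\sum_{k\ge2}\frac{\one_{|x-X_k(t)|\le1/N}}{|x-X_k(t)|^2}.\]
By \eqref{eq:secant} with $\ell=1/N$, there is a constant $C_1$ such that
\begin{equation}\label{eq:EN}
|E_N(t,x)-E_N(t,x')|\le C_1|x-x'|\big(h(t,x)+h(t,x')\big)+C_1\big(e(t,x)+e(t,x')\big).
\end{equation}
Set $r_\circ:=N^{-1/2}$. For $\lambda\ge1$ to be chosen, consider the event
\[G:=\Big\{\int_0^\sigma h(t,X_1(t))\,dt\le\lambda,\quad\int_0^\sigma e(t,X_1(t))\,dt\le r_\circ\Big\}.\]
By \eqref{eq:one}, these two integrals have expectations at most $CL$ and $C/N$ under $\Q$. Therefore
\begin{equation}\label{eq:G}
\Q(G^c)\le C\big(L/\lambda+N^{-1/2}\big).
\end{equation}
For $0\le s<t\le T$, we also define
\[G_{s,t}:=G\cap\{t\le\sigma\}\cap\Big\{(t-s)\int_s^th(u,X_1(u))\,du\le\frac1{8C_1}\Big\}.\]

The next lemma is the key estimate. It uses nothing about the paths $X_2,\dots,X_N$ except their $\Gc$-measurability.

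\begin{lemma}[Two-time estimate]\label{lem:two}
For $k\ge2$, $0\le s<t\le T$ and $r,r'\ge r_\circ$,
\[\Q\Big(G_{s,t},\ |X_1(s)-X_k(s)|\le r,\ |X_1(t)-X_k(t)|\le r'\Big)\le C(r\wedge r')^3\Big(1\wedge\frac{r\vee r'}{t-s}\Big)^3.\]
\end{lemma}

\begin{proof}
Condition on $\Gc$. The event then takes the form $\{Z_1(0)\in A\}$ for some set $A\subset\D$. Take two points of $A$, and let $\xi$ be the difference of the corresponding position paths. The noise cancels in this difference, so $\dot\xi$ is the difference of the velocities and $\ddot\xi$ is the difference of the forces. Set
\[m:=|\xi(s)|\vee|\xi(t)|\le2(r\vee r'),\qquad S:=\sup_{[s,t]}|\xi|,\qquad J:=\int_s^t|\ddot\xi|.\]
Comparing $\xi$ with its chord on $[s,t]$ gives
\[S\le m+(t-s)J,\qquad\sup_{[s,t]}|\dot\xi|\le\frac{2m}{t-s}+J.\]
Both trajectories satisfy the conditions defining $G_{s,t}$. Hence \eqref{eq:EN} yields
\[(t-s)J\le\tfrac14S+2C_1Tr_\circ.\]
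It follows that $(t-s)J\le\frac13m+Cr_\circ$, and thus
\[\sup_{[s,t]}|\dot\xi|\le C\,\frac{r\vee r'}{t-s}.\]

Let $u=s$ if $r\le r'$, and $u=t$ otherwise. At time $u$, all trajectories issued from $A$ have their position in a ball of radius $r\wedge r'$. Their velocities are bounded by $R$ and lie in a set of diameter at most $C(r\vee r')/(t-s)$. The density bound of Lemma~\ref{lem:test} at time $u$ gives the claim.
\end{proof}

\begin{proposition}\label{prop:cost}
For the stopping time \eqref{eq:sigma}, we have
\[\kappa\le C\Big(\frac{L^{3/2}}{N\nu}\Big)^{1/4}.\]
\end{proposition}

\begin{proof}
Let $\mathcal R$ be the set of radii $r=2^{-j}$ with $r_\circ\le r\le1$, and set $g(y):=\sum_{r\in\mathcal R}r^{-2}\one_{|y|\le r}$. Then
\[|K_\e(y)|\le C\big(1+g(y)+|y|^{-2}\one_{|y|\le r_\circ}\big).\]
Accordingly, $\theta_k\le C(N^{-1}+\theta_k'+\theta_k'')$, where
\[\theta_k':=\frac1n\int_0^\sigma g(X_k-X_1)\,dt,\qquad
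\theta_k'':=\frac1n\int_0^\sigma\frac{\one_{|X_k-X_1|\le r_\circ}}{|X_k-X_1|^2}\,dt.\]

\smallskip\noindent\emph{Close encounters.}
By \eqref{eq:one}, we have $\E_\Q\sum_k\theta_k''\le Cr_\circ$. Since $1\wedge x^2\le x$ for $x\ge0$, we obtain
\begin{equation}\label{eq:near}
\E_\Q\Big[1\wedge\frac1\nu\sum_k(\theta_k'')^2\Big]\le\frac1{\sqrt\nu}\,\E_\Q\sum_k\theta_k''\le\frac C{\sqrt{N\nu}}.
\end{equation}

\smallskip\noindent\emph{Distant encounters.}
On the event $G$, cut $[0,\sigma]$ into consecutive intervals $I$ such that
\[|I|\int_Ih(u,X_1(u))\,du=\frac1{8C_1},\]
except for the last interval, for which the inequality $\le$ holds. By Cauchy-Schwarz,
\[\sum_I\Big(|I|\int_Ih\Big)^{1/2}\le\sqrt{T\lambda},\]
so there are at most $C\sqrt\lambda$ intervals. If $s<t$ lie in the same interval, then $G_{s,t}$ holds. Write $g_k(t):=g(X_k(t)-X_1(t))$. A second application of Cauchy-Schwarz gives
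\[\one_G(\theta_k')^2\le\frac{C\sqrt\lambda}{N^2}\iint_{0\le s<t\le T}\one_{G_{s,t}}\,g_k(s)g_k(t)\,ds\,dt.\]
We now take expectations and apply Lemma~\ref{lem:two}. Since $\int_0^\infty(1\wedge\frac ru)^3du=\frac32r$, we find
\begin{align}
\E_\Q\big[\one_G(\theta_k')^2\big]
&\le\frac{C\sqrt\lambda}{N^2}\sum_{r,r'\in\mathcal R}\frac{(r\wedge r')^3(r\vee r')}{r^2(r')^2}\nonumber\\
&=\frac{C\sqrt\lambda}{N^2}\sum_{r,r'\in\mathcal R}\frac{r\wedge r'}{r\vee r'}
\le\frac{C\sqrt\lambda\,L}{N^2}.\label{eq:far}
\end{align}

\smallskip\noindent\emph{Conclusion.}
Combining \eqref{eq:G}, \eqref{eq:near} and \eqref{eq:far}, the quantity $a$ of Lemma~\ref{lem:hide} satisfies
\[a\le C\Big(\frac L\lambda+\frac{\sqrt\lambda\,L}{N\nu}+\frac1{\sqrt{N\nu}}\Big).\]
Choose $\lambda=(N\nu)^{2/3}$. The first two terms then equal $(L^{3/2}/(N\nu))^{2/3}$. By \eqref{eq:wlog}, we deduce $a\le C(L^{3/2}/(N\nu))^{1/2}$, and the claim follows from \eqref{eq:kappa}.
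\end{proof}

\section{Stability and conclusion}\label{sec:stab}
\begin{proof}[Proof of Theorem~\ref{th:main}]
We first prove \eqref{eq:main} for the kernel $K_\e$, up to an error that vanishes with $\e$. On the canonical space, set
\[D_i(t):=1\wedge\sup_{s\le t}|Z_i(s)-\bar Z_i(s)|,\qquad u(t):=\E_\Q[D_1(t)]+\kappa.\]
By \eqref{eq:sigma}, the variable $D_1(t)=D_1(t\wedge\sigma)$ is $\Fc_\sigma$-measurable. The symmetry of $\Pm$ and the definition of $\kappa$ therefore give
\begin{equation}\label{eq:PD}
\E_\Pm[D_i(t)]=\E_\Pm[D_1(t)]\le u(t),\qquad1\le i\le N.
\end{equation}
For $k\ge2$, we have
\[D_k(t)\le D_k(t\wedge\sigma)+\one_{\sigma<t}\le D_k(t\wedge\sigma)+D_1(t).\]
The last two terms are $\Fc_\sigma$-measurable and take values in $[0,1]$. By \eqref{eq:PD}, we deduce
\begin{equation}\label{eq:QD}
\E_\Q[D_k(t)]\le\big(\E_\Pm[D_k(t)]+\kappa\big)+\E_\Q[D_1(t)]\le2u(t).
\end{equation}

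We next estimate the field. Let $\bar\mu_t:=\frac1N\sum_i\delta_{\bar Z_i(t)}$. We replace successively $K_\e$ by $K$, the points $X_k$ by $\bar X_k$, the average over $k\ge2$ by the average over all labels, and $\bar\mu_t$ by $f(t)$. Using \eqref{eq:loglip}, an optimal coupling and the concavity of $\omega$, we get
\[\|E_N(t)-E(t)\|_{L^1(B_R)}\le C\Big(\e+\frac1n\sum_{k\ge2}\omega(D_k(t))+\frac1N+\omega\big(W_1(\bar\mu_t,f(t))\big)\Big).\]
The measures $\bar\mu_t$ and $f(t)$ are the images of their initial values under the H\"older map $\Psi_t$. Hence $\E_\Q W_1(\bar\mu_t,f(t))\le C\eta_N^c$ for some $c>0$. By Jensen's inequality and \eqref{eq:QD},
\begin{equation}\label{eq:field}
\E_\Q\|E_N(t)-E(t)\|_{L^1(B_R)}\le C\Big(\omega(u(t))+\e+\frac1N+\omega(\eta_N^c)\Big).
\end{equation}

Now subtract the equations for $Z_1$ and $\bar Z_1$. Under $\Q$, using \eqref{eq:E} and $r\le\omega(r)$ on $[0,1]$, we find
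\[D_1(t)\le\sup_{s\le T}|b_s|+C\int_0^t\omega(D_1(s))\,ds+\int_0^t\one_{s\le\sigma}\,|E_N-E|(s,X_1(s))\,ds.\]
The field $E_N-E$ is $\Gc$-measurable, so the last term is controlled by \eqref{eq:one} and \eqref{eq:field}. This yields
\[u(t)\le\delta+C\int_0^t\omega(u(s))\,ds,\qquad
\delta:=\kappa+C\Big(\sqrt\nu+\e+\frac1N+\omega(\eta_N^c)\Big).\]
Osgood's lemma gives $1\wedge u(T)\le C\delta^{1/C}$. We insert Proposition~\ref{prop:cost}, note that $1/N\le\nu$ by \eqref{eq:wlog}, and recall \eqref{eq:PD}. We obtain
\[\E_\Pm[D_1(T)]\le C\Big(\frac{L^{3/2}}{N\nu}+\nu+\eta_N+\e\Big)^{1/C}.\]

Let $\e\downarrow0$ with $N$ and $\nu$ fixed. By Lemma~\ref{lem:wp}, the regularized solution coincides with the exact one on $[0,T]$ with probability tending to $1$. This proves \eqref{eq:main}.

Finally, $\eta_N\to0$ implies $F_{N,k}^\circ\rightharpoonup f_\circ^{\otimes k}$ for every $k$, by~\cite[Proposition~I.2.2]{Szn}. Thus $(\bar Z_1(t),\dots,\bar Z_k(t))$ converges in law to $f(t)^{\otimes k}$. Under \eqref{eq:nu}, estimate \eqref{eq:main} and symmetry transfer this convergence to $(Z_1(t),\dots,Z_k(t))$.
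\end{proof}

\section{Extension to integrable forces}\label{sec:ext}
For a general integrable kernel, the estimate \eqref{eq:loglip} is not available. We therefore compare densities instead of trajectories.

\begin{proof}[Proof of Theorem~\ref{th:L1}]
The torus has unit volume, so
\[N^{-1/2}\|K\|_{L^1}\le s_N\le\|K\|_{L^1}.\]
Mollifying an almost optimal decomposition of $K$, we may write $K_\e=K'+K''$ with
\[N^{-1/2}\|K'\|_{L^2}+\|K''\|_{L^1}\le2s_N,\qquad\|K'\|_{L^1}\le3\|K\|_{L^1}.\]
Fix $R$ such that $f=0$ for $|v|\ge R-1$, and let $\sigma:=T\wedge\inf\{t:|V_1(t)|\ge R\}$.

\smallskip\noindent\emph{Step 1. Cost of hiding.}
Let $\theta_k',\theta_k''$ be defined as $\theta_k$, with $K',K''$ in place of $K_\e$. By \eqref{eq:one} and Cauchy-Schwarz in time,
\[\E_\Q\sum_k(\theta_k')^2\le\frac CN\|K'\|_{L^2}^2,\qquad\E_\Q\sum_k\theta_k''\le C\|K''\|_{L^1}.\]
Hence $\E_\Q(\sum_k\theta_k^2)^{1/2}\le Cs_N$. Lemma~\ref{lem:hide} then gives $\kappa\le C(s_N^2/\nu)^{1/4}$.

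\smallskip\noindent\emph{Step 2. Law of the test particle.}
Along the flow \eqref{eq:flow}, the Vlasov equation yields
\[\frac d{dt}f(t,Y,V)=\big(E_N(t,Y+b_t)-E(t,Y)\big)\cdot\nabla_vf(t,Y,V).\]
The flow preserves volume, and $E=K\ast\rho_f$ is Lipschitz in $x$. Therefore
\begin{equation}\label{eq:Delta}
\Delta(t):=\int_\D\sup_{s\le t}|f(s,\Phi_sz)-f_\circ(z)|\,dz\le C\int_0^t\big(\|E_N(s)-E(s)\|_{L^1}+|b_s|\big)\,ds.
\end{equation}
The conditional density of $Z_1(t)$ given $\Gc$ is a translate of $f_\circ\circ\Phi_t^{-1}$ by $(b_t,0)$. It is thus within $\Delta(t)+C|b_t|$ of $f(t)$ in $L^1$. Moreover, $f$ vanishes at the exit point of any trajectory with $\sigma<t$, so $\Q(\sigma<t\,|\,\Gc)\le\Delta(t)$.

Set $u(t):=\E_\Q[\Delta(t)]+\kappa+\sqrt\nu$. For $A\in\Fc_t$, the event $A\cap\{\sigma\ge t\}$ belongs to $\Fc_\sigma$. Applying this to $A$ and to $A^c$ gives
\begin{equation}\label{eq:TVt}
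\sup_{A\in\Fc_t}|\Pm(A)-\Q(A)|\le\kappa+\Q(\sigma<t)\le u(t).
\end{equation}
Let $\Xi:=(X_k,V_k-w_k)_{k\ge2}$, which is $\Gc$-measurable under $\Q$. The following bound thus holds under $\Q$, and by \eqref{eq:TVt} it also holds under $\Pm$:
\begin{equation}\label{eq:indep}
\big\|\Law(Z_1(t),\Xi(t))-f(t)\otimes\Law(\Xi(t))\big\|_{TV}\le Cu(t).
\end{equation}

\smallskip\noindent\emph{Step 3. Field estimate.}
Fix $t$. Under $\Pm$, let $\rho^{(k)}$ be the conditional law of $X_k$ given $X_1,\dots,X_{k-1}$. By symmetry and \eqref{eq:indep},
\[\E_\Pm\|\rho^{(k)}-\rho_f\|_{TV}\le Cu(t).\]
The functions $K'(\cdot-X_k)-K'\ast\rho^{(k)}$ are martingale differences in $L^2(\T^d)$, with norms at most $2\|K'\|_{L^2}$. It follows that
\[\E_\Pm\Big\|\frac1N\sum_{k=1}^NK_\e(\cdot-X_k)-K_\e\ast\rho_f\Big\|_{L^1}
\le\frac{2\|K'\|_{L^2}}{\sqrt N}+C\|K'\|_{L^1}u(t)+2\|K''\|_{L^1}.\]
Replacing this average by $E_N$ costs at most $C\|K\|_{L^1}/N\le Cs_N$. Also, $\|E_N-E\|_{L^1}\le2\|K\|_{L^1}$ holds deterministically. We can thus return to $\Q$ by \eqref{eq:TVt}, and we obtain
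\[\E_\Q\|E_N(t)-E(t)\|_{L^1}\le C\big(u(t)+s_N+\|K-K_\e\|_{L^1}\big).\]
Inserting this in \eqref{eq:Delta} and applying Gr\"onwall's inequality gives
\[u(T)\le C\big(\kappa+\sqrt\nu+s_N+\|K-K_\e\|_{L^1}\big).\]
Since $s_N\le C(s_N^2/\nu)^{1/4}$, Step~1 and \eqref{eq:indep} yield the stated estimate.

\smallskip\noindent\emph{Step 4. Propagation of chaos.}
By \eqref{eq:one} and \eqref{eq:TVt},
\[\E_\Pm[1\wedge|w_2(t)|]\le u(t)+\Q(\sigma<t)+\E_\Q[\theta_2]\le2u(t)+C/N.\]
We may therefore replace $V_2-w_2$ by $V_2$ when testing \eqref{eq:indep} against bounded Lipschitz functions. This shows that $F_{N,2}(t)\rightharpoonup f(t)^{\otimes2}$. By symmetry, all marginals then converge~\cite[Proposition~I.2.2]{Szn}.
\end{proof}

\appendix
\section{Well-posedness of the particle system}\label{sec:app}
The argument below controls the singularity by the Fisher information, in the spirit of~\cite{FHM}.

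\begin{lemma}\label{lem:wp}
Assume \eqref{eq:init} and \eqref{eq:K}, and fix $N$, $\nu>0$ and $T>0$. Let $\tau_\e$ be the first time at which two particles of the system with kernel $K_\e$ are at distance at most $\e$. Then the probability that $\tau_\e\le T$ tends to $0$ as $\e\downarrow0$. Consequently, \eqref{eq:SDE} has a unique global collision-free strong solution, which coincides with the regularized one up to time $\tau_\e$.
\end{lemma}

\begin{proof}
In this proof, constants may depend on $N,\nu,T$, but not on $\e$. Let $F$ be the law of the regularized system. Iterating \eqref{eq:init} gives $F_N^\circ\le\Lambda^N$. Since the drift is Lipschitz and divergence-free, the standard entropy inequality holds:
\[\int F(T)\log F(T)+4\nu\int_0^T\!\!\int\sum_i|\nabla_{x_i}\sqrt F|^2\le N\log\Lambda.\]
Comparison with a density proportional to $e^{-|Z|/m}$, for $m=1+\E|Z(T)|$, gives
\[\int F(T)\log F(T)\ge-C\log\big(2+\E|Z(T)|\big).\]
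Set
\[A:=\E\int_0^T\sum_{i\ne j}|X_i-X_j|^{-2}\,dt.\]
Hardy's inequality, $\int_{\R^3}\phi^2|x|^{-2}\le4\int_{\R^3}|\nabla\phi|^2$, now yields $A\le C\log(2+\E|Z(T)|)<\infty$. On the other hand, the equations and \eqref{eq:K} give $\E\sup_{t\le T}|Z(t)|\le C(1+A)$. Hence $A\le C$, and $\sup_{t\le T}|V(t)|$ exceeds a level $R$ with probability at most $C/R$.

Until $|V|$ reaches $R$, the positions are Brownian motions with a drift bounded by $R$. By Girsanov's theorem and Cauchy-Schwarz,
\[\Pm(\tau_\e\le T)\le C/R+C_R\,p_\e^{1/2},\]
where $p_\e$ is the corresponding probability for Brownian motions without drift. The initial positions are almost surely distinct, and three-dimensional Brownian motion does not hit points. Hence $p_\e\to0$, and the first claim follows by letting $\e\downarrow0$ and then $R\uparrow\infty$.

By pathwise uniqueness, the regularized solutions agree with one another, and with any solution of \eqref{eq:SDE}, up to time $\tau_\e$. The times $\tau_\e$ increase to infinity almost surely, so these solutions define the global one.
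\end{proof}

\end{document}
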